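\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}

\title{Kronecker moduli spaces are globally rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\CC{{\mathbb{C}}}
\def\KK{{\mathbb{K}}}
\def\PP{{\mathbb{P}}}
\def\ZZ{{\mathbb{Z}}}
\def\cB{{\mathcal{B}}}
\def\cC{{\mathcal{C}}}
\def\cD{{\mathcal{D}}}
\def\cK{{\mathcal{K}}}
\def\cM{{\mathcal{M}}}
\def\cN{{\mathcal{N}}}
\def\cO{{\mathcal{O}}}
\def\cP{{\mathcal{P}}}
\def\cU{{\mathcal{U}}}
\def\cV{{\mathcal{V}}}
\def\cW{{\mathcal{W}}}
\def\cX{{\mathcal{X}}}
\def\cY{{\mathcal{Y}}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
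\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\begin{abstract}
We prove that a moduli space of stable Kronecker modules with coprime dimension vector has no smooth projective degeneration other than itself. This extends the theorem of Hwang and Mok on Grassmannians to a three-parameter family of Fano manifolds of Picard number one, which in general have no dense orbit. The same proof applies to two series of quotients of Lagrangian Grassmannians and of spinor varieties.
\end{abstract}

\maketitle

\section{Introduction}

A complex projective manifold $X$ is \emph{infinitesimally rigid} if $H^1(X,T_X)=0$. It is \emph{globally rigid} if, in any smooth projective family over a connected base with one fiber isomorphic to $X$, all the fibers are isomorphic to $X$. The second property is much harder to establish than the first. Hwang and Mok proved it for Hermitian symmetric spaces \cite{hm98}, and eventually for the rational homogeneous spaces of Picard number one \cite{hm05}. There is one exception, the orthogonal Grassmannian $OG(2,7)$ \cite{pp}.

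In \cite{dg}, Manivel completed the proof that smooth projective symmetric varieties of Picard number one are infinitesimally rigid. He asked whether the double Cayley Grassmannian is globally rigid, and recalled that certain locally rigid sections of the spinor tenfold are not. Kim and Park answered his question positively \cite{kp}. Global rigidity is also known for the symmetric varieties attached to composition algebras \cite{cfl} and for odd symplectic Grassmannians \cite{hl}. As far as we know, every Fano manifold of Picard number one that has been proved globally rigid has a dense orbit under its automorphism group.

A large supply of infinitesimally rigid Fano manifolds comes from another source. For coprime integers $a,b$, let $N(m;a,b)$ be the moduli space of stable \emph{Kronecker modules} $\CC^a\otimes\CC^m\ra\CC^b$. When its dimension is positive, it has the following properties.
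\begin{enumerate}
\item It is a Fano manifold of dimension $mab-a^2-b^2+1$, Picard number one and index $m$ \cite{drezet}. For $a=1$ it is a Grassmannian.
\item Its vector fields form the Lie algebra $\mathfrak{sl}_m$ \cite{bbfr}. So for each $m$, only finitely many of these varieties can have a dense orbit.
\item It is infinitesimally rigid \cite{bbfpr,bp}.
\end{enumerate}
Our main result is that the global statement holds without any exception.

\medskip\noindent{\bf Theorem}. {\it The following Fano manifolds of Picard number one are globally rigid:
\begin{enumerate}
\item all the Kronecker moduli spaces $N(m;a,b)$, with $a$ and $b$ coprime;
\item for $m\ge 5$ odd, the quotients by $PGL_2$ of the Lagrangian Grassmannian of $\CC^2\otimes\CC^m$ and of the spinor variety of $\CC^2\otimes\CC^{2m}$, as defined in section 2.1.
\end{enumerate}}

\medskip
In particular there are globally rigid Fano manifolds of Picard number one and arbitrarily large dimension whose automorphism group has dimension eight. The theorem covers the variety $N(4;2,3)$ of determinantal nets of quadrics \cite{eps}. By \cite{drezet} it also covers the moduli spaces of sheaves of height zero on $\PP^2$, when there are no strictly semistable sheaves.

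Each of our varieties is a quotient $X=S/\!\!/H$ of a Hermitian symmetric space by a projective linear group. The lines of $S$ project to rational curves on $X$, which we call \emph{Hecke curves} by analogy with \cite{nr}. Following the strategy of Hwang and Mok, we specialize these curves to a smooth limit $X_0$. The flat geometric structure that one would like to recognize lives on an $H$-bundle over $X$, and this bundle is not known to extend across $X_0$. So we work with invariant vector fields on $S$, whose coefficients are functions on $X$. We show that the Maurer--Cartan form of $S$ has no pole along $X_0$ in a suitable gauge. This produces a semistable sheaf on $X_0$. Coprimality forces this sheaf to be a tensor product, and the family is then trivial.

For the series $N(3;a,a+1)$, Hecke curves are not of minimal degree and do break. An additional argument is needed, which we give in section 7. We have not been able to say anything about non-projective limits.

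\section{Geometric description}

\subsection{Three series of quotients}
Let $V$ and $E$ be vector spaces, with $\dim V=a$. We let $W=V\otimes E$ and $H=PGL(V)$.

For $a>0$ a stable Kronecker module $W\ra\CC^b$ is surjective, hence determined by its kernel. So $N(m;a,b)$ is a quotient of a Grassmannian by $H$. There are isomorphisms \cite{drezet}
$$N(m;b,a)\simeq N(m;a,b)\simeq N(m;a,ma-b).$$
Using them to make $a+b$ minimal, we may suppose that $a\le b\le ma/2$. If $a\le 1$ we get a point or a Grassmannian, and \cite{hm98} applies. We are left with the quotients $X=S/\!\!/H$, where $S\subset G(c,W)$ is one of the following varieties.
\begin{itemize}
\item[(A)] $\dim E=m\ge 3$, the integers $a,b$ are coprime with $2\le a<b\le ma/2$, and $S=G(c,W)$ with $c=ma-b$.
\item[(C)] $a=2$, and $E$ is a quadratic space of odd dimension $m\ge 5$. Then $W$ is symplectic, $c=m$, and $S$ is its Lagrangian Grassmannian.
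\item[(D)] $a=2$, and $E$ is a symplectic space of dimension $2m$, with $m\ge 5$ odd. Then $W$ is quadratic, $c=2m$, and $S$ is the family of maximal isotropic spaces to which the spaces $v\otimes E$ belong.
\end{itemize}
The \emph{border series} is the case of type A where $m=3$ and $b=a+1$.

We let $\epsilon=1$ in types A and C, and $\epsilon=2$ in type D. The Pl\"ucker line bundle on $S$ is $\cO(\epsilon)$. Two distinct points on a line of $S$ are subspaces that meet in codimension $\epsilon$.

\subsection{Stability}
For $U\in S$ and a proper nonzero subspace $V'\subset V$, let
$$\delta(U,V')=\frac{c}{a}\dim V'-\dim\big(U\cap (V'\otimes E)\big).$$
By the Hilbert--Mumford criterion, $U$ is semistable if and only if all these numbers are nonnegative. They never vanish. Indeed $a$ and $c$ are coprime in types A and C, while in type D the intersection has even dimension and $m$ is odd. So semistable points are stable. A stable module has only scalar automorphisms, hence the stable locus is a principal $H$-bundle
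$$q:S^s\lra X$$
over a projective manifold.

\begin{lemma}\label{delta}
\begin{enumerate}
\item The complement of $S^s$ has codimension at least three, and at least four if $X\ne N(3;2,3)$.
\item Let $U\in S$ be general. Outside the border series, $\delta(U,V')\ge\epsilon$ for all $V'$. In the border series this fails for at most finitely many $V'$. For those, $V'$ and $U\cap(V'\otimes E)$ are lines and $\delta(U,V')=1-1/a$.
\end{enumerate}
\end{lemma}

\proof Let $a'=\dim V'$, $a''=a-a'$ and $k=\dim U\cap(V'\otimes E)$.

In type A, for fixed $V'$ and $k$ the corresponding $U$ form a locus of codimension $kl$, where $l=b-ma'+k$. When $V'$ varies, the codimension is at least $kl-a'a''$. Let $x=b/a$ and $y=c/a$, so that $1<x\le y$ and $x+y=m$. Then
$$\delta=a'y-k=a''x-l.$$
If $\delta<0$, then $k\ge a'+1$ and $l\ge a''+1$, so $kl-a'a''\ge a+1$. If moreover $a=2$ and $m\ge 4$, then $k+l=m-2\delta\ge 5$ and $kl-a'a''\ge 5$. This proves (1).

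If $\delta<1$, then $k\ge\lfloor a'y\rfloor\ge a'$ and $l\ge\lfloor a''x\rfloor\ge a''$. For $U$ general we must have $kl\le a'a''$, so all these inequalities are equalities. Since $y\ge 3/2$, this forces $a'=1$ and $y<2$. Hence $m=3$, and $l=a-1$ gives $b=a+1$. The variety of such pairs $(U,V')$ has the same dimension as $S$, whence the finiteness.

In types C and D, the codimension for fixed $V'$ is $k(k+1)/2$ and $k(k-1)/2$ respectively, and $V'$ moves in $\PP^1$. So $k\le\epsilon$ when $U$ is general, and then $\delta\ge\epsilon$. An unstable point has $k\ge 3$, respectively $k\ge 6$, for some $V'$. \qed

\begin{prop}\label{basic}
The variety $X$ is Fano and infinitesimally rigid. Its Picard group is generated by a line bundle $L$ with $q^*L=\cO(a)$. There are an integer $j$ prime to $a$, and a vector bundle $\cV$ on $X$, such that
$$q^*\cV=V\otimes\cO(j),\qquad \det\cV=L^j.$$
\end{prop}

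\proof The center $\mu_a$ of $SL(V)$ acts on $\cO(1)$ by a faithful character. In types A and C this is because $c$ is prime to $a$. In type D, a maximal torus of $SL_2$ acts on the fiber of $\cO(1)$ at a fixed point $v\otimes E$ with the odd weight $\pm m$. Since $\Pic X=\Pic^H(S^s)=\Pic^H(S)$, the statements on $L$ and $\cV$ follow by descent.

On $S^s$ we have the exact sequence
\begin{equation}\label{tangent}
0\lra\fh\otimes\cO\lra T_S\lra q^*T_X\lra 0,
\end{equation}
which shows that $X$ is Fano. If the unstable locus has codimension at least four, then $H^1(S^s,T_S)=H^1(S,T_S)=0$ and $H^2(S^s,\cO)=H^2(S,\cO)=0$. Taking invariants we get $H^1(X,T_X)=0$. For $N(3;2,3)$ we refer to \cite{bbfpr,bp}. \qed

\section{Hecke curves}

Degrees of curves will be taken with respect to $L$. A \emph{Hecke curve} is a map $q\circ\tilde f$, where $\tilde f:\PP^1\ra S^s$ is a line. Equivalently, it is a map $f:\PP^1\ra X$ of degree $a$ along which the $H$-bundle is trivial. This is an open condition, and the lift $\tilde f$ is unique once one of its points is chosen. So the lines of $S^s$ through a point $s$ form an open subset of the space of pointed stable maps of degree $a$ through $q(s)$.

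The next computation is modelled on that of Sun for vector bundles on curves \cite{sun}.

\begin{lemma}\label{degree}
Let $f:\PP^1\ra X$ be a map of degree $d>0$ passing through a general point.
\begin{enumerate}
\item Outside the border series, $d\ge a$.
\item In the border series, suppose that $d\le a$ and that $f$ is not a Hecke curve. Let $M$ be the module defined by the general point. Then $f$ factors through $\PP\Ext^1(M'',M')$, for one of the finitely many exact sequences
$$0\lra M'\lra M\lra M''\lra 0$$
with $M'$ of dimension $(1,2)$. Either it comes from a line and $d=a-1$, or it comes from a map of degree two and $d=a=2$.
\end{enumerate}
\end{lemma}

\proof If the $H$-bundle is trivial along $f$, then $f$ lifts to $S$ and $a$ divides $d$. Suppose that it is not. Let $\cV_i\subset f^*\cV$ be the sum of the factors of degree at least $i$, and let $a_i$ be its rank. Then $0<a_i<a$ for at least one $i$.

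The tautological bundle of $S$, twisted by $\cO(j)$, descends to a subbundle $\cU\subset\cV\otimes E$. Let $k_i$ be the rank of $f^*\cU\cap(\cV_i\otimes E)$. The $i$-th graded piece of $f^*\cU$ is a subsheaf of a sum of copies of $\cO(i)$, so its degree is at most $i(k_i-k_{i+1})$. Therefore
$$\frac{\epsilon d}{a}=\frac{c}{a}\deg f^*\cV-\deg f^*\cU=r+\sum_{i:\;0<a_i<a}\Big(\frac{ca_i}{a}-k_i\Big)$$
for some integer $r\ge 0$. Each term of the sum is at least one of the numbers $\delta(U,V')$ attached to our general point. So Lemma \ref{delta} gives (1).

In case (2) the terms are positive and are not integers. Hence $r=0$, all the terms equal $1-1/a$, and their number $e$ is $1$, or $2$ if $a=2$. Up to a twist, $f^*\cV=\cO(e)\oplus\cO^{a-1}$. Since $r=0$, the graded pieces of $f^*\cU$ are given by constant subspaces. So the family of modules defined by $f$ is an extension of $M''\otimes\cO$ by $M'\otimes\cO(e)$. \qed

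\begin{lemma}\label{lines}
Let $U\in S$ be general. Outside the border series, all the lines through $U$ are contained in $S^s$. In the border series, those that are not form a subset of codimension at least two.
\end{lemma}

\proof If $U'$ is collinear with $U$, then $\delta(U',V')\ge\delta(U,V')-\epsilon$. This gives the first claim. In the border series, $\delta(U',V')<0$ requires $V'$ to be one of the finitely many lines of Lemma \ref{delta}, and $U'\cap(V'\otimes E)$ to be a plane. Then $U\cap U'$ contains $U\cap (V'\otimes E)$, and $U+U'$ is contained in $U+V'\otimes E$. These conditions define a copy of $\PP^{c-2}\times\PP^1$ in $\PP^{c-1}\times\PP^{b-1}$, of codimension $a$. \qed

\section{Smooth limits}

\subsection{The setting}
Let $A=\CC[[t]]$ and $\KK=\CC((t))$. An infinitesimally rigid Fano manifold $Z$ of Picard number one is globally rigid if and only if every smooth projective $A$-scheme with generic fiber $Z_\KK$ has special fiber isomorphic to $Z$. Indeed, having fiber $Z$ is an open condition. In both settings, the possible limits are the manifolds whose Hilbert point lies in the closure of the orbit of that of $Z$.

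So from now on $\cX$ is a smooth projective $A$-scheme with generic fiber $X_\KK$ and special fiber $X_0$. We will prove that $\cX\simeq X_A$.

We have $\Pic\cX=\Pic X_\KK=\ZZ L$. So $L$ is ample and $X_0$ is Fano. Since $H^1(\cO_{X_0})=H^2(\cO_{X_0})=0$, line bundles on $X_0$ extend uniquely, and $\Pic X_0=\ZZ L$.

Let $T$ be the relative tangent bundle of $\cX$. Let $R$ be the local ring of $\cX$ at the generic point of $X_0$. It is a discrete valuation ring with uniformizer $t$, fraction field $F=\KK(X)$ and residue field $\kappa=\CC(X_0)$. An object over $F$ will be called \emph{integral} if it is defined over $R$. The completed strict henselization of $R$ is $\bar R\simeq\bar\kappa[[t]]$. Since $\bar\kappa\simeq\CC$ as a field, theorems of complex geometry apply over it.

We will use the standard properties of free rational curves \cite[II.3]{kollar}. A rational curve through the geometric generic point of $X_0$ is free, so it deforms to a free curve on the generic fiber. By Lemma \ref{degree} its degree is at least $a$, or at least $a-1$ in the border series.

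Let $\cM\ra\cX$ be the space of stable maps of genus zero and degree $a$, with one marked point, to the fibers of $\cX$. Let $\cM_R$ be its restriction over $R$, and $\psi$ the cotangent line at the marked point.

\begin{lemma}\label{quasi}
Sections of powers of $\psi$ define a morphism from $\cM_R$ to a weighted projective space. Two stable maps have the same image if and only if they agree on the marked component, have the same nodes on it, and have trees of the same degrees attached at these nodes.
\end{lemma}

\proof This is Givental's contraction onto the space of quasi-maps. Embed $\cX_R$ in $\PP^r_R$ so that the tautological section is $[1:0:\cdots:0]$. Restrict a stable map to its marked component, and replace each attached tree by a base point of the same degree. This operation is algebraic in families \cite[Lemma 2.6]{lly}.

The complement of the marked point is an affine line with direction $\psi$. We get polynomials $p_0,\ldots,p_r$ on this line, with $p_0$ monic and of larger degree than the others. Put the origin at the barycenter of the roots of $p_0$. The remaining coefficients are then sections of positive powers of $\psi$. If they all vanished, the marked component would be contracted and would carry a single node, contrary to stability. \qed

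\subsection{Gauges}
Let $G=\Aut^0(S)\subset PGL(W)$, and fix $o\in S$. We have the usual grading $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$, where $\fg_0\oplus\fg_1$ is the stabilizer of $o$ and $\fg_{-1}=T_oS$. The lines through $o$ form a variety $\cC\subset\PP\fg_{-1}$, equal in our three types to
$$\PP^{c-1}\times\PP^{b-1},\qquad v_2(\PP^{m-1}),\qquad G(2,2m).$$
Let $\hat\cC\subset\fg_{-1}$ be the cone over $\cC$ with the origin removed. The Levi subgroup $G_0$ maps onto $\Aut^0(\cC)$, and the kernel is the group of homotheties of $\fg_{-1}$.

A \emph{gauge} is an element $g\in G(F)$ such that $s=g\cdot o$ lies over the tautological $F$-point of $X$. Gauges exist, since $q$ and $G\ra S$ are locally trivial in the Zariski topology.

Let $\hat\cM$ parametrize the points of $\cM$ together with a nonzero tangent vector to the source at the marked point. A vector $\xi\in\hat\cC$ gives a tangent vector $g_*\xi$ to a line through $s$. So a gauge defines a rational map $\hat\cC\times\cX\dashrightarrow\hat\cM$. We say that $g$ is \emph{adapted} if this map is an open immersion on some open subset $\Omega$ that meets $\hat\cC\times X_0$, and if the image of $\Omega$ consists of irreducible free curves.

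\begin{prop}\label{adapted}
There exists an adapted gauge.
\end{prop}

\proof We postpone the border series to section 7. In the other cases, the lower bound on degrees shows that every geometric point of $\cM_R$ is an irreducible free curve, birational onto its image. So $\cM_R$ is smooth and projective over $R$, and $\psi$ is ample by Lemma \ref{quasi}. By Lemma \ref{lines}, any gauge $g$ identifies $\cC_F$ with a connected component of the generic fiber, and $\psi$ with $\cO(1)$. Let $\cK$ be the closure of this component.

The geometric special fiber of $\cK$ is isomorphic to $\cC$. In types C and D this is the global rigidity of projective spaces and Grassmannians \cite{ko,hm98}. In type A, the lines of the two rulings have degree one with respect to the ample bundle $\psi$. They therefore specialize to two unsplit covering families, which are numerically independent and have anticanonical degrees $c$ and $b$. By Occhetta's theorem \cite{occ}, a manifold of dimension $c+b-2$ with two such families is $\PP^{c-1}\times\PP^{b-1}$.

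Since $H^1(\cC,T_\cC)=0$, the scheme of isomorphisms from $\cC_R$ to $\cK$ is an $\Aut(\cC)$-torsor. The component containing the $F$-point given by $g$ is an $\Aut^0(\cC)$-torsor. Its quotient by a Borel subgroup is projective and has an $F$-point, hence an $R$-point. So the torsor reduces to the Borel subgroup, and it is trivial because $R$ is local.

By Hilbert's Theorem 90, $G_0(F)$ maps onto $\Aut^0(\cC)(F)$. Multiplying $g$ by an element of $G_0(F)$, we may thus suppose that $\cC_F\simeq\cK_F$ extends over $R$. The isomorphism between $\cO(-1)$ and $\psi^\vee$ on the generic fiber then extends up to a power of $t$. We absorb this power in a homothety. \qed

\section{The Maurer--Cartan form}

A gauge $g$ extends to an equivariant rational map $\tilde g:S_\KK\dashrightarrow G$, by the formula $\tilde g(h\cdot s)=hg$ for $h\in H$. For $\xi\in\fg_{-1}\otimes F$, let $e_\xi=\tilde g_*\xi$. These are exactly the $H$-invariant rational vector fields on $S_\KK$. They act as derivations on $F=\KK(S)^H$.

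The form $\omega=\tilde g^{-1}d\tilde g$ is $H$-invariant. For $\xi,\eta\in\fg_{-1}$ we can therefore write
$$\omega(e_\xi)=\xi+\omega_0(\xi)+\omega_1(\xi),\qquad [e_\xi,e_\eta]=e_{\tau(\xi,\eta)},$$
with $\omega_i\in\Hom(\fg_{-1},\fg_i)\otimes F$ and $\tau\in\Hom(\wedge^2\fg_{-1},\fg_{-1})\otimes F$.

When $g$ is adapted, we denote by $\cN$ the scheme of parametrized curves $f:\PP^1\ra\cX$ such that $(f,0,\partial_z)$ belongs to $\Omega$. It is open in the relative Hom scheme, and comes with a smooth map
$$\cN\lra\Omega,\qquad f\mapsto(\xi(f),f(0)).$$
The next lemma adapts the integrability argument of \cite{hm98}, in which the curves through a fixed point sweep out integral manifolds.

\begin{lemma}\label{torsion}
If $g$ is adapted, then $e_\xi$ preserves $R$ for all $\xi\in\fg_{-1}$, and $\tau$ is integral.
\end{lemma}

\proof On $\cN$ we have $dq(e_{\xi(f)})=f'(0)$, which has no pole. Since $\hat\cC$ spans $\fg_{-1}$, the linear map $\xi\mapsto dq(e_\xi)$ is integral. This is the first claim.

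Let $\cD$ be the relative tangent bundle of the smooth map $\cN\ra\cX$ given by $f\mapsto f(\infty)$. It is integrable, and its fiber at $f$ is $H^0(f^*T(-\infty))$. Over $\KK$ the curve $f$ lifts to a line $\tilde f$. By (\ref{tangent}), any $J\in\cD_f$ lifts to a unique section $\tilde J$ of $\tilde f^*T_S$ vanishing at $\infty$. Define $\lambda(J)\in\fg_{-1}$ by
$$\tilde J(0)=e_{\lambda(J)}.$$
This does not depend on the choice of $\tilde f$. Along a leaf of $\cD$ we can keep $\tilde f(\infty)$ fixed. Then $f\mapsto\tilde f(0)$ is a map from the leaf to $S$ whose differential is $J\mapsto e_{\lambda(J)}$. So for local sections $J,J'$ of $\cD$,
\begin{equation}\label{bracket}
\tau(\lambda(J),\lambda(J'))=\lambda([J,J'])-J\cdot\lambda(J')+J'\cdot\lambda(J),
\end{equation}
where $\tau$ is evaluated at $f(0)$.

Now $zJ$ is a section of $f^*T$ vanishing at $0$, and its lift vanishing at $0$ is $z\tilde J$. Under this deformation, the derivative of $\tilde f'(0)$ is $\tilde J(0)$. Hence
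$$\lambda(J)=d\xi(zJ).$$
The right hand side makes sense on the whole of $\cN$. So $\lambda$ has no pole along the special fiber. Moreover it maps $\cD_f$ onto $T_{\xi(f)}\hat\cC$ for every $f$, since $\cN\ra\Omega$ is smooth.

If $\tau$ had a pole, then by (\ref{bracket}) its leading coefficient would vanish on all the spaces $\wedge^2T_\xi\hat\cC$. But these spaces span $\wedge^2\fg_{-1}$. In types C and D this is because $\wedge^2\fg_{-1}$ is an irreducible $G_0$-module. In type A, any two decomposable tensors $u\otimes v'$ and $u'\otimes v$ are tangent to $\hat\cC$ at $u\otimes v$. \qed

\medskip
For $\theta\in\Hom(\fg_{-1},\fg_i)$, let $\partial\theta(\xi,\eta)=[\theta(\xi),\eta]-[\theta(\eta),\xi]$. Since $S$ is not a projective space, $\fg$ is the full prolongation of $\fg_{-1}\oplus\fg_0$ \cite[Theorem 5.3]{yam}. In other words,
\begin{enumerate}
\item the kernel of $\partial$ on $\Hom(\fg_{-1},\fg_0)$ consists of the maps $[Y,\cdot\,]$ with $Y\in\fg_1$;
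\item $\partial$ is injective on $\Hom(\fg_{-1},\fg_1)$.
\end{enumerate}

\begin{prop}\label{mc}
There exists an adapted gauge for which $\omega_0$ and $\omega_1$ are integral.
\end{prop}

\proof The components of degrees $-1$ and $0$ of the Maurer--Cartan equation read
\begin{align*}
\partial\omega_0(\xi,\eta)&=\tau(\xi,\eta),\\
\partial\omega_1(\xi,\eta)&=\omega_0(\tau(\xi,\eta))-e_\xi\cdot\omega_0(\eta)+e_\eta\cdot\omega_0(\xi)-[\omega_0(\xi),\omega_0(\eta)].
\end{align*}
Start from any adapted gauge. By Lemma \ref{torsion} and (1), there is $Y\in\fg_1\otimes F$ such that $\omega_0-[Y,\cdot\,]$ is integral. Replace $g$ by $g\exp(Y)$. The vector fields $e_\xi$ do not change, so the gauge remains adapted, while $\omega_0$ is replaced by $\omega_0-[Y,\cdot\,]$. The right hand side of the second equation is now integral. By (2), so is $\omega_1$. \qed

\section{Lattices}

We fix a gauge as in Proposition \ref{mc}. A vector bundle on $X_\KK$, together with an $R$-lattice in its fiber over $F$, defines a reflexive sheaf on $\cX$. Such a sheaf is locally free outside a subset of codimension at least two in $X_0$, and its restriction to $X_0$ is torsion free.

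The point $s$ identifies $\cV_F$ with $V\otimes F$ up to a scalar, which we choose. Lift $g$ to $GL(W\otimes F)$. Let $\cW$ be the extension of $\cV\otimes E$ defined by the lattice
$$\cW_R=g(W\otimes R).$$

\begin{lemma}\label{semistable}
The restriction $\cW_0$ of $\cW$ to $X_0$ is slope semistable, of slope $j/a$.
\end{lemma}

\proof Let $f_0$ be a general point of the special fiber of $\cN$. Being a general free curve, it avoids any given subset of codimension two in $X_0$. Lift it to an $A$-point $f$ of $\cN$. Over $\KK$, let $\tilde f$ be the line lifting $f$ through the point $s(f(0))$. It identifies $f_\KK^*\cW$ with $W\otimes\cO(j)$. At the generic point of the special fiber of $\PP^1_A$, the lattice $f^*\cW$ is spanned, up to a scalar, by the columns of $\gamma(z)=\tilde g(\tilde f(z))$.

The logarithmic derivative $\gamma^{-1}\gamma'$ is the value at $f(z)$ of $\omega(e_\xi)$, for $\xi=\xi(f(\cdot+z))$. By Proposition \ref{mc} it belongs to $\fg\otimes A[[z]]$. Solving the differential equation, we find that $\gamma(0)^{-1}\gamma(z)\in G(A[[z]])$. Being rational, this matrix is regular in a neighbourhood of the point $z=t=0$.

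So, up to a power of $t$, the vector bundles $f^*\cW$ and $\gamma(0)(W\otimes A)\otimes\cO(j)$ on $\PP^1_A$ agree in codimension one. They are therefore equal, and $f_0^*\cW$ is a sum of copies of $\cO(j)$. Since $f_0$ has degree $a$, every subsheaf of $\cW_0$ has slope at most $j/a$. \qed

\medskip
We now use that $j$ is prime to $a$. The argument is in the spirit of Langton's uniqueness theorem for stable reductions \cite{langton}.

\begin{prop}\label{tensor}
There exist $h\in H(F)$, and $h'\in G(\KK)$ commuting with $H$, such that $g\in hh'\,G(R)$.
\end{prop}

\proof Fix a nonzero vector $e_0\in E$, and define two lattices by
$$\cV_R=\{v\in V\otimes F,\; v\otimes e_0\in\cW_R\},\qquad \Lambda=\{e\in E\otimes\KK,\; \cV_R\otimes e\subset\cW_R\}.$$
The first is an $R$-lattice. It defines an extension of $\cV$ whose restriction $\cV_0$ to $X_0$ injects into $\cW_0$. Since $\det\cV_0=L^j$, Lemma \ref{semistable} shows that $\cV_0$ is semistable. It is even stable, because $\Pic X_0=\ZZ L$ and its rank $a$ is prime to $j$.

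The second is an $A$-lattice, and we get a morphism
$$\cV_0\otimes(\Lambda/t\Lambda)\lra\cW_0$$
between semistable sheaves of slope $j/a$. Modulo sheaves supported in codimension two, such sheaves form an abelian category, in which $\cV_0$ is simple with endomorphism ring $\CC$. So the kernel is generically of the form $\cV_0\otimes\Lambda'$, for some subspace $\Lambda'\subset\Lambda/t\Lambda$. If the class of $e\in\Lambda$ lies in $\Lambda'$, then $\cV_R\otimes e\subset t\cW_R$, and therefore $e\in t\Lambda$. Hence $\Lambda'=0$. The ranks being equal, Nakayama's lemma gives
$$\cW_R=\cV_R\otimes_A\Lambda.$$

Choose $h\in GL(V\otimes F)$ and $h'\in GL(E\otimes\KK)$ such that $\cV_R=h(V\otimes R)$ and $\Lambda=h'(E\otimes A)$. In types C and D, $g$ is a similitude, so the bilinear form on $\cW_R$ is a multiple of a unimodular form. The same must then hold on $\Lambda$. Unimodular forms over $\CC[[t]]$ are constant, so we can choose $h'$ to be a similitude of $E$. In all cases $h$ and $h'$ define points of $G$; in type D we use here that $GSp(E)$ is connected. Finally $(hh')^{-1}g$ belongs to $G(F)\cap PGL(W)(R)=G(R)$. \qed

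\medskip\noindent{\it Proof of the Theorem}. The element $h'$ acts on $X_\KK$. Compose the identification $\cX_\KK=X_\KK$ with its inverse, and replace $g$ by $(hh')^{-1}g$. This changes neither $\omega_0$ and $\omega_1$, nor the action of the $e_\xi$ on $F$. So we may suppose that $g\in G(R)$, and hence that $s\in S(R)$.

Consider the map
$$T_R\oplus(\fh\otimes R)\lra s^*T_S,\qquad (D,Y)\mapsto ds(D)+Y\cdot s.$$
It is bijective over $F$, and its target is generated over $R$ by the vectors $e_\xi$, for $\xi\in\fg_{-1}$. Write $e_\xi=ds(D)+Y\cdot s$. Then $D=dq(e_\xi)$ is integral by Lemma \ref{torsion}. Moreover
$$\omega(e_\xi)=g^{-1}(D\cdot g)+\mathrm{Ad}(g^{-1})Y,$$
so $Y$ is integral by Proposition \ref{mc}. Our map is therefore bijective over $R$.

Let $s_0:X_0\dashrightarrow S$ be the reduction of $s$. We have just shown that the map $H\times X_0\dashrightarrow S$ sending $(h,x)$ to $h\cdot s_0(x)$ is dominant. So $q\circ s_0$ is well defined and dominant. This means that $R$ is the local ring of $X_A$ at the generic point of its special fiber. Thus $\cX$ and $X_A$ are isomorphic in codimension one. They have the same anticanonical ring, and so they are isomorphic. \qed

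\section{The border series}

It remains to prove Proposition \ref{adapted} for $X=N(3;a,a+1)$, with $a\ge 2$. Here $\dim X=a^2+a$, and $\cC=\PP^{2a-2}\times\PP^a$ has dimension $3a-2$. The limit of $\cC$ could a priori be singular. We will see that if it were, one connected component of its singular locus would be distinguished. This will be excluded by monodromy.

\subsection{Minimal curves}
The minimal degree is now $a-1$. Recall that the curves of minimal degree through a general point $x$ are immersed at $x$, and that their tangent map to $\PP T_x$ is finite \cite{keb} and birational onto its image \cite{hm04}.

\begin{lemma}\label{web}
At a general point $x\in X_0$, the tangent directions to the curves of degree $a-1$ form a finite disjoint union of linear spaces $\PP\Theta_i$ of dimension $3a-5$. The curves tangent to $\Theta_i$ sweep out a variety whose normalization is $\PP^{3a-4}$, on which $L$ restricts to $\cO(a-1)$. No $\Theta_i$ is invariant under monodromy.
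\end{lemma}

\proof We begin with $X$. In the notation of Lemma \ref{degree}, $\Hom(M'',M')=0$ because $M$ is stable. So $\Ext^1(M'',M')$ has dimension $3a-3$. The tangent directions to the minimal curves are therefore contained in finitely many linear spaces of dimension at most $3a-5$. The space of these curves through a general point has pure dimension $3(a-1)-2=3a-5$. So each of its components is a projective space, with $\psi=\cO(1)$.

The space of pointed curves of degree $a-1$ is smooth and projective over $R$, and $\psi$ is ample on it. By \cite{ko}, the components of its geometric special fiber are again projective spaces with $\psi=\cO(1)$. The tangent map embeds them linearly.

By \cite[Theorem 3.1]{araujo}, the curves of each family come from the lines in the fibers of a $\PP^{3a-4}$-bundle, which is generically finite over $X_0$. The ramification divisor has degree zero on these lines. So the map to $X_0$ is \'etale along a general fiber. This fiber is immersed with trivial normal bundle, and it is the normalization of its image.

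The last two arguments are those of \cite{hwang}. Near $x$ the $\Theta_i$ are integrable distributions, whose leaves through $x$ are the immersed projective spaces $P_i$. If $\Theta_i\cap\Theta_j\ne 0$, then $P_i$ and $P_j$ share a curve through $x$. On this curve, the map from the ample bundle $T_{P_j}$ to the trivial normal bundle of $P_i$ is zero. Hence $\Theta_i=\Theta_j$.

Finally, an invariant $\Theta_i$ would define a foliation of $X_0$ of positive codimension, regular along its general leaf. This leaf is compact, and a divisor swept out by leaves would not meet it. This is impossible in Picard number one. \qed

\subsection{A limit of Segre varieties}
We fix any gauge. It identifies the Hecke curves through the generic point with an open subset $\cC_F^\circ$ of $\cC_F$.

\begin{lemma}\label{model}
There is a normal scheme $\cY$, flat and projective over $R$, with an ample line bundle $\psi$, having the following properties.
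\begin{enumerate}
\item Its generic fiber is $(\cC_F,\cO(1,1))$.
\item Its geometric special fiber $Y$ is integral. Near the generic point of the special fiber, $(\cY,\psi)$ is an open subset of $(\cM_R,\psi)$ made of irreducible free curves.
\item No connected component of the singular locus $\Sigma$ of $Y$ is invariant under $\mathrm{Gal}(\bar\kappa/\kappa)$.
\item The linear system $|\psi|$ is generically finite on $Y$.
\end{enumerate}
\end{lemma}

\proof A component passing through the generic point has degree at least $a-1$. So the geometric points of $\cM_R$ are of three kinds:
\begin{itemize}
\item[(i)] an irreducible curve;
\item[(ii)] a marked curve of degree $a-1$, with a curve of degree one attached;
\item[(iii)] only when $a=2$, a contracted marked component with two lines attached.
\end{itemize}
In cases (i) and (iii) all the components are free, so the stack $\cM_R$ is smooth over $R$ at these points. Let $\cK$ be the normalization of the closure of $\cC_F^\circ$, and let $\cB\subset\cK$ be the locus of reducible curves.

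\smallskip\noindent{\it First step: the other components.} Suppose that $a=2$. An unstable extension of $M''$ by $M'$ has a submodule that splits it. So each plane $\PP\Ext^1(M'',M')$ maps finitely to $X$. Its stable conics through the given point form a four-dimensional family. This is a component of $\cM_{\bar F}$, distinct from that of the Hecke curves.

The double covers of lines lie in the closures of these components, since the space of lines is smooth over $R$. So do the maps of kind (iii) whose two lines belong to the same pencil. As smooth points of $\cM_R$, they do not lie on $\cK$.

So for every $a\ge 2$, the points of $\cK$ have no automorphisms. Moreover $\cK_F\setminus\cB=\cC_F^\circ$ by Lemma \ref{degree}.

\smallskip\noindent{\it Second step: the contraction.} Let $\rho:\cK\ra\cY$ be given by the Stein factorization of the morphism of Lemma \ref{quasi}. It is an isomorphism outside $\cB$. Along the curves of kind (ii), the bundle $\psi$ is generated by the sections that define the tangent map. So $\psi$ and the tangent map both descend to $\cY$ there.

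A fiber of $\rho$ made of curves of kind (iii) is a product $Q=\PP^1\times\PP^1$ of two pencils of lines. When $Q$ lies in the special fiber, its conormal bundle in $\cK_{\bar R}$ is
$$\cO(1,0)\oplus\cO(0,1)\oplus\cO,$$
where the three factors correspond to the two nodes and to $t$. The symmetric powers of this bundle have no higher cohomology, and their sections form a polynomial ring in five variables, one of which is $t$. By the theorem on formal functions, $\cY$ is smooth over $R$ at $\rho(Q)$. The bundle $\psi$ is trivial on $Q$, hence on its formal neighbourhood, and again it descends.

Up to finitely many choices, a point of $\rho(\cB)$ is determined by a minimal curve and a point on it. So the fibers of $\rho(\cB)$ over $R$ have dimension at most $3a-4$. By Lemma \ref{lines}, $\cY_F$ and $\cC_F$ are then normal polarized varieties which agree in codimension one. This proves (1).

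The locus $\Sigma$ is contained in $\rho(\cB)$, so it has codimension at least two in $Y$. A general complete intersection curve in $Y$ is thus smooth. It is connected, being a specialization of a connected curve. Hence $Y$ is irreducible and generically reduced. It is reduced since $\cY$ is normal, and this proves (2).

The points of $\Sigma$ come from curves of kind (ii). So the tangent map is defined on $\Sigma$, and takes its values in the disjoint union of the $\PP\Theta_i$. Statement (3) follows from Lemma \ref{web}.

\smallskip\noindent{\it Third step: generic finiteness for $a\ge 3$.} Let $f$ be the curve on $X_0$ given by a general point of $Y$. If $h^0(f^*T(-2))=1$, the tangent map is an immersion at $f$ and we are done.

Otherwise $f$ deforms with two general points $x,x'$ fixed. By bend and break \cite[II.5]{kollar}, these two points lie on a reducible or nonreduced cycle of rational curves of degree $a$. The components through $x$ and $x'$ have degree $a-1$. Since $2(a-1)>a$, they coincide. So $f$ is contained in one of the varieties swept out by the minimal curves through $x$. As $x$ is a general point of that variety, $f$ lifts to its normalization. By Lemma \ref{web}, $a-1$ divides $a$, a contradiction.

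\smallskip\noindent{\it Fourth step: generic finiteness for $a=2$.} Now $\dim Y=4$, $\psi^4=6$ and $h^0(Y,\psi)\ge 9$. Fujita's inequality \cite[(4.2)]{fujita},
$$\dim\mathrm{Bs}|\psi|<\dim Y+\psi^4-h^0(Y,\psi),$$
shows that the base locus is finite. Suppose that $|\psi|$ is not generically finite. Then its general fibers are curves, all passing through one base point $p$. This point is smooth on $Y$, because $\psi$ is generated along $\Sigma$.

The image is a nondegenerate threefold in a projective space of dimension at least eight, so its degree is at least six. Three general divisors of $|\psi|$ therefore meet along six fibers, each of degree one. Such a fiber is smooth at $p$, and transverse at $p$ to any divisor of $|\psi|$ that does not contain it. Its tangent line is thus killed by the differentials of three general sections, but not by those of all the sections. So these differentials span the cotangent space at $p$. The intersection of three general divisors is then smooth at $p$, a contradiction. \qed

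\begin{lemma}\label{segre}
The scheme $\cY$ is smooth over $R$, and $Y\simeq\cC$.
\end{lemma}

\proof We work over $\bar R$, and write $\cC=\PP^{n_1}\times\PP^{n_2}$, with $n_1,n_2\ge 2$. The two rulings of the generic fiber extend to foliations $T_1,T_2$, which are regular at a general point $y\in Y$. Choose a section of $\cY$ through $y$. Let $\cP_i$ be the normalization of the closure of the $i$-th ruling through this section.

The special fiber $P_i$ of $\cP_i$ has degree one, so it is integral. It carries at least $n_i+1$ independent sections of $\psi$. By \cite{ko} it is a projective space, and $\cP_i=\PP^{n_i}_{\bar R}$. The image of $\nu_i:P_i\ra Y$ is the closure of the leaf of $T_i$ through $y$.

Suppose that $\nu_i^{-1}(\Sigma)$ contains a divisor, for $i=1$ or $i=2$. Any two divisors of $P_i$ meet, so they are all mapped into the same connected component of $\Sigma$. Since $Y$ is irreducible, this component does not depend on the general point $y$. It is then Galois invariant, contrary to Lemma \ref{model}. So $\nu_i^{-1}(\Sigma)$ has codimension at least two in $P_i$.

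Extend $\cO(1,0)$ to a line bundle on the smooth locus of $\cY$. Fix a section $\varphi$ of it, defined over $R$ and not identically zero on $Y$. We may suppose that $\varphi(y)\ne 0$. A general line in $\cP_i$ avoids $\Sigma$, so its degree is preserved by specialization. Hence $\varphi$ restricts to a linear form on $P_1$, which defines a hyperplane $\Pi$. On $P_2\setminus\nu_2^{-1}(\Sigma)$ it restricts to a nonzero constant.

Suppose that $T_1\cap T_2\ne 0$ at $y$. The map defined by $|\psi|$ is an embedding near $y$, so it embeds $P_1$ and $P_2$ as linear spaces. These two linear spaces meet along a linear space $Z$ of positive dimension. The maps $\nu_1$ and $\nu_2$ agree on $Z$ near $y$, hence on the whole of $Z$. The section $\varphi$ vanishes on $Z\cap\Pi$ when seen from $P_1$, but not when seen from $P_2$. So $\nu_1(Z\cap\Pi)$ is contained in $\Sigma$. Since $Z\cap\Pi$ is connected and nonempty, we obtain a Galois invariant component of $\Sigma$ as before. This is again a contradiction.

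So $T_1$ and $T_2$ are transverse at $y$, and the formal neighbourhood of $y$ in $\cY$ is the product of the two formal leaves. This means that the birational map $\cP_1\times_{\bar R}\cP_2\dashrightarrow\cY_{\bar R}$, given by the identity of the generic fiber, is a local isomorphism at $(y,y)$. Both special fibers being irreducible, it is an isomorphism in codimension one. Since $\cO(1,1)$ and $\psi$ are ample, it is an isomorphism. \qed

\medskip
The last two paragraphs of the proof of Proposition \ref{adapted} now apply with $\cY$ in place of $\cK$. By Lemma \ref{model} (2), the gauge they produce is adapted. This completes the proof of the Theorem.

\medskip\noindent{\it Question}. The constructions of types C and D also make sense for $m=3$. The first gives the quintic del Pezzo threefold. The second gives a Fano manifold of dimension $12$ and index $5$, to which our arguments do not apply as they stand. Is it globally rigid?

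\medskip\noindent{\it Question}. Which Fano quiver moduli of higher Picard number are rigid under Fano deformations? There must be exceptions, since the variety of flags of points and lines in $\PP^3$ is one \cite{ww}.

\end{document}
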